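\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\K}{\mathbb K}
\newcommand{\ga}{\mathfrak a}
\newcommand{\gP}{\mathfrak P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\bG}{\underline{G}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\sq}{\square}
\DeclareMathOperator{\Ht}{ht}
\DeclareMathOperator{\den}{den}
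\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}

\title{Upper bounds for Maass forms on classical groups of large rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We improve the local sup norm bound by an exponent proportional to the rank for Hecke--Maass forms on Siegel modular varieties, and more generally on isometry groups of Hermitian forms that become $Sp_{2r}(\R)$, $SL_{r+1}(\R)$ or a complex group at an infinite place.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Exponents in the sup norm problem}

Let $Y$ be a locally symmetric space of noncompact type, with dimension $n$ and rank $r$. Let $\psi$ be a joint eigenfunction of the invariant differential operators on $Y$, with $\|\psi\|_2=1$ and $(\Delta+\lambda^2)\psi=0$. The local bound of Sarnak \cite{Sa} says that on any compact set $\Omega\subset Y$,
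\begin{equation}\label{local}
\|\psi|_\Omega\|_\infty\ll(1+\lambda)^{(n-r)/2}.
\end{equation}
Without arithmetic assumptions, the known improvements of (\ref{local}) are at most logarithmic \cite{Be,Lu}.

When $Y$ is a congruence quotient and $\psi$ is also a Hecke eigenfunction, one can lower the exponent by some $\delta>0$. This was discovered by Iwaniec and Sarnak \cite{IS}, who obtained $\delta=1/12$ for surfaces. Their method of amplification was extended to $Sp_4(\Z)$ by Blomer and Pohl \cite{BP}, and to $SL_{r+1}(\Z)$ by Blomer and Maga \cite{BM}; see \cite{MZ,BHMM} for later work on general linear groups. The most general result is that of Marshall \cite{Ma}, which gives a saving for every quasi-split real group other than the products of odd special unitary groups.

Marshall's exponent $\delta$ depends on the group in an unspecified way. Gillman \cite{Gi} made the exponent of \cite{BM} explicit, and it tends to zero rapidly with $r$. In both arguments, one shows that \emph{all} the Hecke correspondences in the amplifier that nearly fix a point satisfy exact equations. This requires a precision that grows with the dimension, and so the amplifier must be very short. The purpose of this paper is to show that, for several families of groups, the saving can instead be made to grow linearly with the rank.

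\subsection{Statement of results}

We begin with the case of Siegel modular varieties, where $n-r=r^2$.

\begin{theorem}\label{siegel}
There is an absolute constant $c>0$ with the following property. Let $r\ge1$, let $Y=Sp_{2r}(\Z)\backslash Sp_{2r}(\R)/U(r)$, and let $\Omega\subset Y$ be compact. Every Hecke--Maass form $\psi$ on $Y$ with $\|\psi\|_2=1$ and $(\Delta+\lambda^2)\psi=0$ satisfies
\[
\|\psi|_\Omega\|_\infty\ll_{r,\Omega}(1+\lambda)^{r^2/2-cr}.
\]
\end{theorem}

For the general statement, let $\cD$ be a division algebra of dimension $e$ over $\Q$ with an involution, and let $F$ be the field of central elements fixed by the involution. Let $\Phi$ be a nondegenerate Hermitian or skew-Hermitian form on $V=\cD^m$, and let $\bG/F$ be its special isometry group. We allow $\cD=F$, in which case $\Phi$ is a symmetric or alternating form. Let $v_0$ be an infinite place of $F$, and put $G_0=\bG(F_{v_0})$. We impose the following condition.

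\medskip
$(\mathsf{S})$: $G_0$ is $Sp_{2r}(\R)$ or $SL_{r+1}(\R)$, or $v_0$ is complex.
\medskip

\noindent
From now on $n$ and $r$ are the dimension and rank of the symmetric space of $G_0$.

\begin{theorem}\label{main}
For every $e$ there are $c>0$ and $r_0$, depending only on $e$, with the following property. Let $\bG$ be as above, and assume $(\mathsf S)$ and $r\ge r_0$. Let $Y$ be a congruence manifold associated to $\bG$ as in Section \ref{secadelic}, and let $\Omega\subset Y$ be compact. Let $\psi$ be a Hecke--Maass form on $Y$ with $\|\psi\|_2=1$ and spectral parameter $\lambda$. Let $\lambda_0$ be the component of $\lambda$ at $v_0$, and put $t=1+\|\lambda_0\|$. If
\begin{equation}\label{reg}
D(\lambda_0)\ge t^{\,n-r-r/10},
\end{equation}
where $D$ is defined in (\ref{Ddef}), then
\[
\|\psi|_\Omega\|_\infty\ll_{Y,\Omega}D(\lambda)^{1/2}\,t^{-cr}.
\]
\end{theorem}

Nothing is assumed about $\bG$ or $\lambda$ at the other infinite places, and $\psi$ need not be tempered at any place. When (\ref{reg}) fails, the local bound is already smaller than (\ref{local}) by a power of the same order. This gives the following strengthening of \cite[Theorem 1.1]{Ma} for our groups.

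\begin{cor}\label{laplace}
Let $\bG$, $Y$ and $\Omega$ be as in Theorem \ref{main}, and suppose that $\bG$ is compact at all infinite places other than $v_0$. There is $c=c(e)>0$ such that every Hecke--Maass form with $\|\psi\|_2=1$ and $(\Delta+\lambda^2)\psi=0$ satisfies $\|\psi|_\Omega\|_\infty\ll(1+\lambda)^{(n-r)/2-cr}$.
\end{cor}

\begin{proof}
We have $t\asymp1+\lambda$ and $D(\lambda_0)\ll t^{n-r}$. Apply Theorem \ref{main} if (\ref{reg}) holds. Otherwise the local bound $\|\psi|_\Omega\|_\infty\ll D(\lambda_0)^{1/2}$ saves $t^{-r/20}$.
\end{proof}

Theorem \ref{siegel} is the case $\cD=\Q$ with $\Phi$ alternating, together with \cite[Theorem 1.1]{Ma} for the finitely many $r<r_0$. Taking $F$ real quadratic gives cocompact lattices in $Sp_{2r}(\R)$ and $SL_{r+1}(\R)$, and taking $F$ imaginary quadratic gives lattices in the complex groups of all four classical types. These examples can be chosen with $e\le8$, so that $c$ is absolute.

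\begin{remark}
The order $r$ appears to be the limit of amplification. An amplifier built from primes of size $N$ saves at most about $N^{1/2}$ for a tempered form, and involves at least $N^{r}$ translates of the point. A compact set holds only $t^{O(r^2)}$ points that are a wavelength apart. This is a heuristic about the method, and we make no claim about the true size of $\psi$.
\end{remark}

\subsection{Structure of the paper}

Section \ref{secamp} proves Theorem \ref{main}, assuming three results that are established afterwards. The framework there is Marshall's: we use his test function, his pre-trace inequality, his smallness inequality, and his device of discarding a set of primes that depends on the point. The difference is that our amplifier has length $t^{cr}$. The denominators of the rational elements to be counted are then far larger than the inverse of the precision to which they return. The following steps deal with this.

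\begin{itemize}
\item {\bf Decay of spherical functions (\S\ref{secsph}):} If $g\in G_0$ has $k$ singular values away from $1$, the spherical function at $g$ is smaller than $t^{-c_0rk}$.

\item {\bf Lagrangian subspaces (\S\ref{seclag}):} As in the doubling method \cite{PR}, we replace $\gamma\in\bG(F)$ by its graph. If $\gamma$ has denominator $M$, the graph is typically spanned by integral vectors of length $M^{1/em}$. It is this much smaller number that has to be compared with $t$.

\item {\bf Counting approximate returns (\S\ref{seccount}):} We count the elements with $k$ singular values away from $1$, losing only a factor $M^{O(k+1)}$. The tool is the system of integral inequalities of Eskin, Margulis and Mozes \cite{EMM1}. We need it with a nearly optimal exponent, in the spirit of \cite{KKLM}.

\item {\bf Diophantine approximation (\S\ref{secdio}):} When $k=0$ no such loss is acceptable. We prove an inverse theorem: with few exceptions, the approximate returns preserve one of a short list of rational quadratic forms. Replacing a real form by an arithmetic one is an idea from \cite{BM}. The principle that many nearly isotropic rational subspaces force a form to be nearly rational appears, in dimension four, in \cite{EMM2}.
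\end{itemize}

\subsection{The role of condition $(\mathsf S)$}

Condition $(\mathsf S)$ ensures that $V\otimes_FF_{v_0}$ is isotypic for the maximal compact subgroup of $G_0$; see Lemma \ref{algebra}. This fails for $SO(a,b)$ and $SU(a,b)$, and Section \ref{secdio} does not carry over to them. For example, let $W$ be a rational definite subspace of dimension $a-1$ in a quadratic space of signature $(a,a)$. Then $SO(W)$ supplies nearly the maximal number of returns at every point of a copy of $\mathbb H^a$, and most of these points are far from rational in the sense we need.

We expect a saving linear in the rank for every almost simple group treated in \cite{Ma}, but we do not prove this. Besides the real orthogonal and unitary groups, our argument omits inner forms of type $A$, and the constant $c$ is not shown to be independent of $e$.

\section{Notation}

\subsection{Constants}

Constants implied by $\ll$ and $\asymp$ may depend on $\bG$, $Y$ and $\Omega$, and so may those in geometric error terms such as $O(\epsilon)$. In contrast, \emph{the constants $C,C_0,C_1,\dots$, and those implied by $O(\cdot)$ in an exponent or a dimension, are independent of the rank}. They depend only on $e$, and on the parameter $A$ where it occurs. We assume throughout that $m$ is large in terms of these, and that $t$, $N$ and $M$ are large.

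\subsection{Algebraic groups}

Let $d$ be the degree of $\cD$ over its center. Over $\overline F$, the group $\bG$ has a standard representation $\St$ of dimension $md$. If the involution is of the first kind, then $\bG$ is symplectic or orthogonal and $V\otimes_F\overline F=\St^d$. If it is of the second kind, then $\bG$ is special linear and $V\otimes_F\overline F=\St^d\oplus(\St^*)^d$. In particular, $r/m$ is bounded above and below in terms of $e$.

Let $B=\mathrm{tr}_{\cD/\Q}\circ\Phi$. Fix an order of $\cD$, and a lattice $\Lambda\subset V$ that is stable under it and on which $B$ is integral. For $\gamma\in\bG(F)$, put $\den(\gamma)=[\Lambda:\Lambda\cap\gamma^{-1}\Lambda]$. For a cocharacter $\mu$ of $\bG$, let $2\|\mu\|^*$ be the sum of its positive weights on the Lie algebra, and let $w(\mu)$ be the sum of its positive weights on $V\otimes_F\overline F$.

\subsection{Adelic groups and Maass forms}\label{secadelic}

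Let $K=\prod K_v\subset\bG(\A)$, with $K_v$ a maximal connected compact subgroup at infinite places and $\prod_{v<\infty}K_v$ compact open. Put $Y=\bG(F)\backslash\bG(\A)/K$. We lift $\Omega$ to a compact subset of $\bG(\A)$. A Hecke--Maass form is an element of $L^2(Y)$ that is an eigenfunction of the invariant differential operators, and of the Hecke algebras outside a fixed finite set of places.

Let $\ga$ be a Cartan subspace for $\bG(F_\infty)$, with restricted roots $\alpha$ of multiplicity $m_\alpha$. Let $\varphi_\nu$ be the spherical function with parameter $\nu\in\ga_\C^*$, where real $\nu$ are tempered. We put
\begin{equation}\label{Ddef}
D(\nu)=\prod_{\alpha>0}(1+|\langle\alpha,\nu\rangle|)^{m_\alpha},
\end{equation}
and use the same notation for $G_0$ and its Cartan subspace $\ga_0$.

\subsection{Metrics}

A subscript $0$ denotes the component at $v_0$. Thus $V_0=V\otimes_FF_{v_0}$ is a summand of $V_\R=V\otimes_\Q\R$. We regard $\cD_0=\cD\otimes_FF_{v_0}$ as an algebra of operators on $V_0$, and put $e_0=\dim_\R\cD_0$.

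Putting $\Phi$ in standard form at each infinite place gives an inner product on $V_\R$ with the following properties. The summands at different places are orthogonal, $\cD\otimes\R$ is closed under adjoints, $K_{v_0}$ acts orthogonally, and $B$ identifies $V_\R$ isometrically with its dual. Define the operator $\theta$ on $V_\R$ by
\begin{equation}\label{theta}
B(u,\theta u')=\langle u_0,u'_0\rangle .
\end{equation}
It vanishes away from $v_0$. On $V_0$ it is orthogonal, normalizes $\cD_0$, and has square $\pm1$.

Let $g\in K_{v_0}\exp(\zeta)K_{v_0}$ with $\zeta\in\ga_0$. We define $k_\epsilon(g)$ to be the least $k$ such that all but $k$ eigenvalues of $\zeta$ on $\St$ lie in an interval $[y-\epsilon,y+\epsilon]$. Here $y=0$ for an involution of the first kind, and $y$ is arbitrary for one of the second kind. If $k_\epsilon(g)=0$, then $\|\zeta\|\ll\epsilon$. For $g\in\bG(F_\infty)$ or $\bG(\A)$ we write $k_\epsilon(g)=k_\epsilon(g_0)$.

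\section{Amplification}\label{secamp}

In this section we prove Theorem \ref{main}. We fix a point $x\in\Omega$, and put $\epsilon=t^{-1/100}$ except in the statements of Proposition \ref{count} and Theorem \ref{inverse}, where $\epsilon$ is a free parameter.

\subsection{The amplifier at infinite places}

Marshall \cite[Section 3.1 and Lemma 3.3]{Ma} constructs a bi-$K_\infty$-invariant function $f_\lambda$ with the following properties. It is supported in a fixed compact set $\cB\subset\bG(F_\infty)$. Its spherical transform is bounded, and decays faster than any power of the distance from the Weyl orbit of $-\Re\lambda$. Finally, every Hecke operator $\cT$, with eigenvalue $\cT(\psi)$, satisfies
\begin{equation}\label{pretrace}
|\cT(\psi)\psi(x)|^2\le\sum_{\gamma\in\bG(F)}(\cT\cT^*)(x^{-1}\gamma x)f_\lambda(x^{-1}\gamma x).
\end{equation}
The following bound is proved in Section \ref{secsph}.

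\begin{prop}\label{spherical}
There is an absolute $c_0>0$ with the following property. If $\nu\in\ga_0^*$ satisfies $\|\nu\|\le2t$ and $D(\nu)\ge t^{\,n-r-r/5}$, then $\varphi_\nu(g)\ll t^{-c_0rk_\epsilon(g)}$ for $g$ in any fixed compact subset of $G_0$.
\end{prop}

By (\ref{reg}), this applies to all $\nu$ within a sufficiently small power of $t$ of $-\Re\lambda_0$. The other $\nu$ contribute negligibly to the inversion formula for $f_\lambda$. Bounding the spherical functions at the other places by $1$, and the Plancherel density by $D$, we obtain
\begin{equation}\label{kernel}
f_\lambda(g)\ll D(\lambda)\,t^{-c_0rk_\epsilon(g)}.
\end{equation}

\subsection{The amplifier at finite places}

Let $\sigma:F\to\C$ induce $v_0$. Fix a Galois number field $E\subset\C$ that contains $\sigma(F)$ and splits $\bG$, and over which a copy of $\St$ in $V\otimes_{F,\sigma}\C$ is defined. If $v_0$ is real, we take this copy and a basis for it to be defined over $E\cap\R$. Let $\cP$ be the set of sufficiently large primes that split completely in $E$. For $p\in\cP$, choose a prime $\gP$ of $E$ above $p$, and let $v$ be the place of $F$ that it induces through $\sigma$. Then $F_v=\Q_p$, the group $\bG_v$ is split, and $K_v$ is hyperspecial. Put
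\[
\tau(p,\mu)=p^{-\|\mu\|^*}1_{K_v\mu(p)K_v}.
\]
For fixed $\mu$ we have $\|\tau(p,\mu)\|_2\asymp1$, and Macdonald's formula shows that the Satake transform of $\tau(p,\mu)$ has bounded coefficients.

Let $\mu_0$ be the coroot of the highest root. It follows that $\tau(p,\mu_0)^2=\sum_{\mu\le2\mu_0}b_\mu\tau(p,\mu)$, with $b_0\asymp1$ and $b_\mu\ll1$. Evaluating on $\psi$, we find a nonzero dominant $\mu_p\le2\mu_0$ with $|\tau(p,\mu_p)(\psi)|\gg1$. For a set $\cQ\subset\cP\cap[N/2,N]$ to be chosen below, let $\cT$ be a sum of the $\tau(p,\mu_p)$, $p\in\cQ$, with coefficients of modulus one chosen so that $\cT(\psi)\gg|\cQ|$.

Each $\tau(p,\mu_p)\tau(p,\mu_p)^*$ is a combination of the $\tau(p,\mu)$ with $\mu\le4\mu_0$, with bounded coefficients. For such $\mu$, the positive weights on $\St$ add up to at most $8$. The Lie algebra is $\wedge^2\St$, $\mathrm{Sym}^2\St$, or the traceless part of $\St\otimes\St^*$. Hence $w(\mu)$ is bounded in terms of $e$, and
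\begin{equation}\label{norms}
N^{\|\mu\|^*}=N^{mw(\mu)/2+O(1)}.
\end{equation}

\subsection{Estimating Hecke returns}

Define
\[
\cM(M)=\{\gamma\in\bG(F):(x^{-1}\gamma x)_\infty\in\cB,\ \den(\gamma)\le M\}.
\]
The next two results are proved in Sections \ref{seccount} and \ref{secdio}. Both are uniform in $x\in\Omega$.

\begin{prop}\label{count}
If $\epsilon\le M^{-9/m}$, the number of $\gamma\in\cM(M)$ with $k_\epsilon(x^{-1}\gamma x)\le k$ is $\ll M^{m/2+O(k+1)}$.
\end{prop}

\begin{theorem}\label{inverse}
For each $A>0$ there is $C=C(e,A)$ such that the following holds when $m\ge C$ and $\epsilon\le M^{-C/m}$. There is a set of at most $M^{C/m}$ symmetric $\Q$-bilinear forms on $V$, each positive definite on $V_0$ and of logarithmic height $\ll\log M$, such that the number of $\gamma\in\cM(M)$ that have $k_\epsilon(x^{-1}\gamma x)=0$ and preserve none of these forms is $\ll M^{m/2-A}$.
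\end{theorem}

The elements that preserve a form are counted locally, as in \cite{Ma}.

\begin{lemma}\label{exact}
Let $Q$ be one of the forms in Theorem \ref{inverse}. For all but $\ll\log M$ primes $p\in\cP$, the following holds for all dominant $0\ne\mu\le4\mu_0$. The $\gamma\in\bG(F)$ that preserve $Q$, lie in $K_v\mu(p)K_v$, and lie in $K_{v'}$ for the other places $v'\mid p$, occupy $\ll p^{\|\mu\|^*-1}$ cosets of $K_v$.
\end{lemma}

\begin{proof}
Let $\pi(\gamma)$ be the matrix of $\gamma$ on $\St$. Restricting the Hermitian form $Q(\overline u,u')$ to $\St\subset V\otimes_\Q\C$ gives a positive definite matrix $S$ over $E$ with ${}^t\overline{\pi(\gamma)}S\pi(\gamma)=S$. Discard the primes for which $S$ or $S^{-1}$ is not $\gP$-integral.

Suppose that $v_0$ is complex. Then $\overline{\gP}$ induces a place $v'\ne v$ of $F$, so $\overline{\pi(\gamma)}^{\pm1}$ is $\gP$-integral. Therefore $\pi(\gamma)$ is too, and there are no $\gamma$ with $\mu\ne0$.

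Suppose that $v_0$ is real, so that $\pi(\gamma)$ and $S$ are real. Let $L\subset\bG_v$ be the stabilizer of $S$. In the special linear case $L=SO(S)$. In the symplectic case, $L$ is the centralizer of the invertible semisimple operator that relates $S$ to the symplectic form. We then also discard the primes for which its minimal polynomial is inseparable modulo $\gP$. In both cases $L$ is a connected reductive group scheme over $\Z_p$, and geometrically it lies in a conjugate of $SO_{r+1}$ or $GL_r$ respectively.

By the Cartan decomposition of $L$ \cite[Section 3.3]{Ti}, the number of cosets is $\ll\max p^{2\|\mu'\|_L^*}$. Here $\mu'$ runs over the cocharacters of $L$ conjugate to $\mu$ in $\bG$, and $2\|\mu'\|_L^*$ is the sum of the positive weights on the Lie algebra of $L$. The subgroups $SO_{r+1}\subset SL_{r+1}$ and $GL_r\subset Sp_{2r}$ are small, which means that $2\|\mu'\|_L^*<\|\mu'\|^*$ for $\mu'\ne0$ \cite[Corollary 7.7]{Ma}. Both sides are integers, as $\mu$ is in the coroot lattice.
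\end{proof}

\subsection{Conclusion}

Let $N=t^{c_1r}$, with $c_1=c_1(e)>0$ small. For each pair $(\mu,\mu')\ne(0,0)$ of dominant cocharacters $\le4\mu_0$, let $M=M_{\mu,\mu'}$ be a large constant multiple of $N^{w(\mu)+w(\mu')}$. Then $N\le M\le N^{O(1)}$, and (\ref{norms}) gives
\begin{equation}\label{normalize}
N^{-\|\mu\|^*-\|\mu'\|^*}M^{m/2}\ll N^{A}
\end{equation}
for some $A=A(e)$. If $c_1$ is small enough, we may apply Proposition \ref{count} and Theorem \ref{inverse} to all these $M$, with this $A$. We obtain $\ll N^{O(1/m)}$ forms in all. Let $\cQ$ be the set of primes in $\cP\cap[N/2,N]$ for which Lemma \ref{exact} holds for all of these forms. As $m$ is large, $|\cQ|\gg N/\log N$.

Let $\Gamma_{\mu,\mu'}$ be the set of $\gamma$ for which $x^{-1}\gamma x$ lies in $\cB\times\operatorname{supp}(\tau(p,\mu)\tau(p',\mu'))$ for some distinct $p,p'\in\cQ$. It is contained in $\cM(M)$. By (\ref{pretrace}) and (\ref{kernel}),
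\[
\frac{|\cQ|^2|\psi(x)|^2}{D(\lambda)}\ll|\cQ|+\sum_{\mu,\mu'}N^{-\|\mu\|^*-\|\mu'\|^*}\sum_{\gamma\in\Gamma_{\mu,\mu'}}t^{-c_0rk_\epsilon(x^{-1}\gamma x)}.
\]
We divide the $\gamma$ into three classes.

By Proposition \ref{count} and (\ref{normalize}), those with $k_\epsilon=k\ge1$ contribute $\ll N^{O(k)}t^{-c_0rk}$. This is bounded if $c_1$ is small.

By Theorem \ref{inverse}, those that have $k_\epsilon=0$ and preserve none of our forms contribute $\ll N^AM^{-A}\le1$.

Finally, fix one of the forms and a pair $p,p'$. The cosets of $\gamma$ at $p$ and $p'$ determine it up to boundedly many possibilities, because $\bG(F)$ is discrete. By Lemma \ref{exact}, each pair of primes contributes $\ll N^{-2}$ if $\mu,\mu'\ne0$. If $\mu$ or $\mu'$ vanishes then only one prime is involved, and it contributes $\ll N^{-1}$. The total over all primes and forms is $\ll N^{O(1/m)}$.

It follows that $|\psi(x)|^2\ll D(\lambda)/|\cQ|$, which proves Theorem \ref{main} with $c=c_1/3$.

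\section{Bounds for spherical functions}\label{secsph}

This section proves Proposition \ref{spherical}. We work on $G_0$, and write $K$ for $K_{v_0}$.

\begin{lemma}
For $\nu\in\ga_0^*$ with $\|\nu\|\le2t$, and bounded $\zeta\in\ga_0$, we have
\begin{equation}\label{L2}
|\varphi_\nu(\exp\zeta)|^4\ll t^nD(\nu)^{-1}\prod_{\alpha>0}(1+t|\alpha(\zeta)|)^{-m_\alpha}.
\end{equation}
\end{lemma}

\begin{proof}
Let $f\in L^2(K\backslash G_0/K)$ be supported in a fixed compact set, so that its spherical transform $\widehat f$ has bounded exponential type. Fix a Schwartz function $b$ of exponential type with $b(0)=1$. The value of $\widehat f(\xi)b(\xi-\nu)$ at $\xi=\nu$ is bounded by a multiple of its $L^2$ norm. By the Logvinenko--Sereda theorem \cite{LS}, this norm is comparable to the $L^2$ norm on the relatively dense set where all $|\langle\alpha,\xi\rangle|\ge1$. On that set the Plancherel density is $\asymp D(\xi)\gg D(\nu)(1+\|\xi-\nu\|)^{-n}$. Hence $|\widehat f(\nu)|^2\ll D(\nu)^{-1}\|f\|_2^2$. By duality, the integral of $|\varphi_\nu|^2$ over a fixed compact set is $\ll D(\nu)^{-1}$.

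Harish-Chandra's integral formula shows that the derivatives of $\varphi_\nu$ of order $j$ are $\ll t^j$ on compact sets. Let $U\subset G_0/K$ be the ball of radius $1/t$ about $\exp\zeta$. Rescaling $U$ and applying Sobolev interpolation gives $|\varphi_\nu(\exp\zeta)|^4\ll t^n\int_U|\varphi_\nu|^2$.

By the integration formula in polar coordinates, $KU$ has volume $\gg t^{-n}\prod(1+t|\alpha(\zeta)|)^{m_\alpha}$. It therefore contains $\gg\prod(1+t|\alpha(\zeta)|)^{m_\alpha}$ disjoint $K$-translates of $U$. They all carry the same integral of $|\varphi_\nu|^2$, and (\ref{L2}) follows.
\end{proof}

Now let $\nu$ be as in Proposition \ref{spherical}. Let $q(\zeta)$ be the number of positive roots, with multiplicity, that satisfy $|\alpha(\zeta)|\ge\epsilon^4$. The right side of (\ref{L2}) is at most $t^{6r/5-24q(\zeta)/25}$, so
\begin{equation}\label{manyroots}
\varphi_\nu(\exp\zeta)\ll t^{-q(\zeta)/25}\qquad\text{if }q(\zeta)\ge3r/2.
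\end{equation}

Let $\zeta$ be dominant with $k=k_\epsilon(\exp\zeta)\ge1$. In type $A$, each eigenvalue of $\zeta$ is more than $\epsilon$ away from at least $k$ others. In the other types the nonzero eigenvalues are among $\pm\zeta_1,\dots,\pm\zeta_r$, and if $|\zeta_i|>\epsilon$ then one of $|\zeta_i\pm\zeta_j|$ exceeds $\epsilon$ for each $j\ne i$. In either case $q(\zeta)\ge rk/5$. It remains to treat those $\zeta$ with $q(\zeta)<3r/2$.

Some simple root is $\gg\epsilon$ on $\zeta$, and so is every root in the nilradical of the corresponding maximal parabolic. This nilradical has dimension at least $3r/2$, unless $G_0=SL_{r+1}(\R)$ and the root is at an end of the Dynkin diagram. Even then $q(\zeta)\ge2r-1$, unless all other simple roots are less than $\epsilon^4$ on $\zeta$. We are left with the case where $k=1$ and, up to a scalar and an error $O(\epsilon^4)$, the matrix $\exp\zeta$ equals $g_1=1+y\,u\,{}^tu$ with $|u|=1$ and $|y|\gg\epsilon$.

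In this case we use the identity
\[
\varphi_\nu(\exp\zeta)^2=\int_K\varphi_\nu(\exp(\zeta)\kappa\exp(\zeta)\kappa^{-1})\,d\kappa.
\]
The $\kappa$ for which the lines through $u$ and $\kappa u$ make an angle less than $\epsilon$ have measure $\ll\epsilon^r$. For any other $\kappa$, put $g_2=\kappa g_1\kappa^{-1}$. Then
\[
{}^t(g_1g_2)(g_1g_2)-1=g_2(g_1^2-1)g_2+(g_2^2-1)
\]
is a sum of two semidefinite matrices of rank one, with the same sign and of size $\gg\epsilon$, whose ranges make an angle $\gg\epsilon$. So it has two eigenvalues of size $\gg\epsilon^3$, and the rest vanish. Thus (\ref{manyroots}) applies to the integrand with $q\ge2(r-1)$. This completes the proof.

\section{Lagrangian subspaces}\label{seclag}

This section and the two that follow concern only the geometry of numbers.

\subsection{The algebra $\cE$}

Let $\cE$ be the algebra of operators on $V_0$ generated by $\cD_0$ and $\theta$. It is closed under adjoints.

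\begin{lemma}\label{algebra}
We have $\cE=\cD_0\oplus\theta\cD_0$. For every nonzero $\xi\in\cE$, the bimodule $\cE\xi\cD_0$ has nonzero intersection with $\cD_0$. The algebra $\cE$ is simple.
\end{lemma}

\begin{proof}
If $G_0=Sp_{2r}(\R)$, then $\cD_0$ is $\R$ or $M_2(\R)$, and $\theta$ is an element of $\cD_0^\times$ times the complex structure on $\St$. So $\cE=\cD_0\otimes\C$, and the claims are clear.

In the other cases there is an invertible central $z\in\cD_0$ with $\theta z=-z\theta$. Take $z=\sqrt{-1}\in F_{v_0}$ if $v_0$ is complex, and $z=(1,-1)$ if $G_0=SL_{r+1}(\R)$. The operators $\xi\mapsto\xi\pm z^{-1}\xi z$ separate $\cD_0$ from $\theta\cD_0$, which gives the first two claims. For the third, note that $\cD_0$ is either simple or has two factors that are exchanged by $\theta$.
\end{proof}

We may therefore write $\cE\simeq M_\ell(\K)$, where $\K$ is $\R$, $\C$ or $\mathbb H$ and has dimension $\beta$. Then $V_0$ is the space of $a\times\ell$ matrices over $\K$, where $\beta\ell^2=2e_0$ and $a=\ell m/2$. The group $\cK$ of orthogonal $\cE$-linear maps of $V_0$ is the compact unitary group of $\K^a$. It preserves $B$, and
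\begin{equation}\label{dimK}
\dim\cK=e_0m^2/4+O(m).
\end{equation}

Let $V^\sq=V\oplus V$ and $\Lambda^\sq=\Lambda\oplus\Lambda$. We give $V^\sq$ the forms $\Phi\oplus-\Phi$ and $B\oplus-B$, again denoted $\Phi$ and $B$, and the sum of the two inner products. We let $\theta$ and $\cE$ act diagonally.

\begin{lemma}\label{free}
Let $C_0=2e^2$, and let $S\subset V_0^\sq$ be a free $\cD_0$-submodule of rank at least $C_0$.
\begin{enumerate}
\item There is a unit vector $u\in S$ with $|\xi u|\gg|\xi|$ for all $\xi\in\cE$, uniformly in $S$.
\item There is $z\in V_0^\sq$ such that $\xi z$ has nonzero orthogonal projection to $S$ for all $\xi\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\xi\ne0$, and let $d_1,\dots,d_{e_0}$ be a basis of $\cD_0$. By Lemma \ref{algebra}, some $\sum\xi_i\xi d_i$ is a nonzero element of $\cD_0$. It has rank at least $C_0$ on $S$, so $\dim\xi S\ge C_0/e_0\ge\dim\cE$. Hence the kernels of $\xi$ on $S$, for $\xi$ in the unit sphere of $\cE$, do not cover $S$. This gives (1), where the uniformity comes from the compactness of the set of $S$. The map sending $z$ to the projection of $\xi z$ has rank $\dim\xi^*S$, so the same argument gives (2).
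\end{proof}

\subsection{Heights}

By a \emph{subspace} of $V^\sq$ we mean a $\cD$-subspace, and a \emph{Lagrangian} is a totally isotropic subspace of dimension $m$. We write $W^\perp$ for the annihilator of $W$ under $B$.

Let $g$ be any $\cD$-linear automorphism of $V_\R^\sq$ that preserves $B$. We move $V^\sq$ and $\Lambda^\sq$ by $g$, so that $v$ has length $|gv|$, and we usually omit $g$ from the notation. The height $\Ht(W)=\Ht_g(W)$ of a subspace is the covolume of $W\cap\Lambda^\sq$. Its successive minima over $\cD$ are denoted $h_1(W)\le h_2(W)\le\cdots$. We use the same terms for quotients of subspaces. The following standard facts hold uniformly in $g$. They follow from Minkowski's and Mahler's theorems, because the minima over $\Z$ are comparable to the $h_i$, each repeated $e$ times.

\begin{itemize}
\item We have $\Ht(W)\asymp\prod h_i^e$, and $W$ has $\asymp\prod\max(1,R/h_i)^e$ lattice vectors of length at most $R$. The quotient of $W$ by the span of its first $j$ minima has minima $\asymp h_{j+1},h_{j+2},\dots$.
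\item We have $\Ht(W^\perp)\asymp\Ht(W)$. If $X$ is a Lagrangian, the minima of $V^\sq/X$ are $\asymp h_i(X)^{-1}$.
\item We have $\Ht(W\cap W')\Ht(W+W')\le\Ht(W)\Ht(W')$.
\item For $v,v'\in\Lambda^\sq$, the element $\Phi(v,v')$ lies in a fixed lattice in $\cD$ and has size $\ll|v||v'|$.
\end{itemize}

For $\kappa\in\cK$, let $L_\kappa\subset V_0^\sq$ be its graph. It is isotropic and stable under $\cE$. We call a Lagrangian $X$ \emph{$(\epsilon,k)$-null} if, for some $\kappa$, all unit vectors in a real subspace of $X_0$ of codimension at most $k$ are within $\epsilon$ of $L_\kappa$. When $k=0$ we say \emph{$\epsilon$-null}. In that case
\begin{equation}\label{nullform}
B(u,\xi u')\ll\epsilon|u||\xi||u'|\qquad(u,u'\in X_0,\ \xi\in\cE).
\end{equation}

For $g=(x_\infty^{-1},x_\infty^{-1})$, the graph of $\gamma\in\cM(M)$ is a Lagrangian of height $\asymp\den(\gamma)$. It is $O(\epsilon)$-null if $k_\epsilon(x^{-1}\gamma x)=0$.

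\subsection{Removing the longest vector}

\begin{lemma}\label{descent}
Let $X$ be a Lagrangian for which $h=h_m(X)$ exceeds a large constant. One can attach to $X$ a Lagrangian $X'$ and a number $R$ with $1\ll R\ll h$, such that $X_1=X\cap X'$ is the span of the first $m-1$ minima of $X$, and
\[
\Ht(X)\asymp(Rh)^e\Ht(X'),\qquad h_m(X')\ll h.
\]
Given $X'$ and dyadic ranges for $R$ and $h$, there are $\ll\prod_i\max(1,Rh_i(X'))^e$ possibilities for $X_1$, and then $\ll h^{2e}$ for $X$.
\end{lemma}

\begin{proof}
The plane $X_1^\perp/X_1$ has height $\asymp1$, so its minima are $\asymp R^{-1},R$ for some $R\gg1$. If $R$ is large, its shortest vector is isotropic by integrality. If $R$ is bounded, the plane has a bounded basis with one of finitely many Gram matrices. As it contains the isotropic line $X/X_1$, it then has an isotropic lattice vector of bounded length. In both cases we get an isotropic line $X'/X_1$ with minimum $\asymp R^{-1}$. The line $X/X_1$ has minimum $\asymp h$, so it is a different line and $h\gg R$. This gives the first assertions.

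The subspace $X_1$ is determined by the line $X_1^\perp/X'\subset V^\sq/X'$, which contains a nonzero lattice vector of length $\ll R$. Then $X$ is determined by a lattice vector of length $\ll h$ in $X_1^\perp/X_1$.
\end{proof}

Define
\[
\alpha_i(g)=\max_{\dim W=i}\Ht_g(W)^{-1},\qquad\alpha(g)=\max_{0\le i\le2m}\alpha_i(g),\qquad s=m/2+3.
\]

\begin{lemma}\label{localcount}
Suppose that $y\alpha_i(g)\le1$ for all $i\le m/2$. Then the number of Lagrangians of height at most $y$ is $\ll(y\alpha(g))^s$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the sum of $\Ht(X)^{-s}$ over these Lagrangians. We show that $\Sigma\ll\alpha(g)^s$. Let $h_*$ be a large constant, and apply Lemma \ref{descent} to those $X$ with $h_m(X)>h_*$. Then $\Ht(X')\le y$. We claim that
\[
\prod_i\max(1,Rh_i(X'))\ll(Rh)^{m/2}.
\]
Suppose that $j$ of the factors exceed $1$. If $j\le m/2$, the claim follows from $h_m(X')\ll h$. Otherwise, let $W$ be the span of the first $m-j$ minima of $X'$. Then $\Ht(W)\ge y$, and the product is $\asymp R^j(\Ht(X')/\Ht(W))^{1/e}\ll R^m$. This proves the claim.

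The $X$ attached to a given $X'$ therefore contribute
\[
\ll\Ht(X')^{-s}\sum_{R\gg1,\ h\ge h_*}(Rh)^{-3e}h^{2e}\ll h_*^{-1}\Ht(X')^{-s},
\]
where the sum is dyadic. So the $X$ with $h_m(X)>h_*$ contribute at most $\Sigma/2$.

Each remaining $X$ annihilates, and hence contains, all lattice vectors shorter than a small constant. Modulo the span of these, there are boundedly many lattice vectors of length at most $h_*$. So there are boundedly many such $X$, and each contributes at most $\alpha(g)^s$.
\end{proof}

\section{Counting approximate returns}\label{seccount}

\subsection{A moment estimate}

Let $a_T^\kappa$ act by $\exp(-T)$ on $L_\kappa$, by $\exp(T)$ on $L_{-\kappa}$, and trivially away from $v_0$. It preserves $B$, and on $V_0^\sq$ we have
\begin{equation}\label{flow}
|a_T^\kappa v|\asymp\exp(-T)|v|+\exp(T)\dist(v,L_\kappa)\qquad(T\ge0).
\end{equation}
We write $\Jac(b|W)$ for the factor by which a linear map $b$ multiplies volume on $W$.

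\begin{lemma}\label{linear}
Uniformly over free $\cD_0$-submodules $W\subset V_0^\sq$, we have
\[
\int_\cK\Jac(a_T^\kappa|W)^{-s}\,d\kappa\ll\exp(O(mT)).
\]
\end{lemma}

\begin{proof}
The Jacobian and its inverse are at most $\exp(O(mT))$, so we may replace $s$ by $s'=\lceil m/2\rceil$. The Jacobians on $W$ and $W^\perp$ are equal, so we may assume that $W$ has rank $i\le m$. Put $\rho=\exp(-2T)$. By (\ref{flow}),
\[
\Jac(a_T^\kappa|W)^{-1}\asymp\rho^{-e_0i/2}\vol\{v\in W:|v|\le1,\ \dist(v,L_\kappa)\le\rho\}.
\]
Choose $\kappa$ and vectors $v_1,\dots,v_{s'}$ in the unit ball of $W$ independently and uniformly. It suffices to show that the probability that all $v_j$ are within $\rho$ of $L_\kappa$ is $\ll\rho^{e_0im/4-O(m)}$.

The $v_j$ together form a $2a\times a'$ matrix $\mathbf v$ over $\K$, where $a'=s'\ell\ge a$. Let $\sigma_1\ge\sigma_2\ge\cdots$ be its singular values, with left singular vectors $(f_j,f_j')\in\K^a\oplus\K^a$. Our event implies $|\kappa f_j-f'_j|\ll\rho/\sigma_j$. For those $j$ with $\rho/\sigma_j$ small, the $f_j$ are then nearly orthogonal and of length $\asymp1$. Applying Gram--Schmidt preserves the form of these conditions, because $\rho/\sigma_j$ increases with $j$. Given the images under $\kappa$ of $j-1$ orthonormal vectors, the image of the next is uniformly distributed on a sphere of dimension at least $\beta(a-j)$. Hence, for fixed $\mathbf v$ and any $b\le a$, the probability is
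\begin{equation}\label{givenv}
\ll\prod_{j\le b}(\rho/\sigma_j)^{\beta(a-j)}.
\end{equation}

We next find a free $\cE$-module $Z\subset V_0^\sq$ of rank $l$, with $i-C_0\le2l\le i$, whose orthogonal projection to $W$ is injective. This is done one generator at a time, by applying Lemma \ref{free}(2) to the orthogonal complement in $W$ of the image obtained so far. The projection $W\to Z$ is then surjective, and uniformly so by compactness.

Projecting $\mathbf v$ to $Z$ does not increase its singular values. It gives a bounded $b\times a'$ matrix, with $b=l\ell\le a$, whose distribution has bounded density. The singular values of this matrix have joint density
\[
\ll\prod_j\sigma_j^{\beta(a'-b+1)-1}\prod_{j<j'}(\sigma_j^2-\sigma_{j'}^2)^\beta\le\prod_j\sigma_j^{\beta(a'+b-2j+1)-1}.
\]
As $a'+b-2j+1>a-j$, the expectation of (\ref{givenv}) is $\ll\rho^{\beta\sum_{j\le b}(a-j)}\le\rho^{\beta b(a-1)/2}$. Finally, $\beta ab/2=e_0lm/2$, which is at least $e_0(i-C_0)m/4$.
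\end{proof}

\begin{lemma}\label{moment}
For $g$ in a compact set, $\int_\cK\alpha(a_T^\kappa g)^s\,d\kappa\ll\exp(O(mT))$.
\end{lemma}

\begin{proof}
We follow \cite[Section 5]{EMM1}. For $S$ in the Lie algebra of $\cK$, let $n(S)$ fix $L_{-1}$ pointwise and send $(u,u)$ to $(u+Su,u-Su)$. Put $a_T=a_T^1$, so that $a_Tn(S)a_T^{-1}=n(\exp(2T)S)$. For $S$ in the unit ball $I$, (\ref{flow}) gives $|a_Tn(S)v|\asymp|a_T^\kappa v|$, where $\kappa=(1+S)(1-S)^{-1}$ is the Cayley transform of $S$. The images of $I/2$ under finitely many translates of this chart cover $\cK$. It therefore suffices to bound the integral of $\alpha(a_Tn(S)g)^s$ over $I/2$.

Fix $T_0$, and let $\mathcal Af(g)$ be the average of $f(a_{T_0}n(S)g)$ over $I$. Let $\omega$ bound the factor by which these elements change any height. Suppose that $W$ attains $\alpha_i(g)$. If every other subspace of dimension $i$ has height greater than $\omega^2\Ht(W)$, then $W$ attains $\alpha_i(a_{T_0}n(S)g)$ for all $S\in I$, and Lemma \ref{linear} applies. Otherwise, the inequality for sums and intersections gives $\alpha_i^2\le\omega^2\alpha_{i-j}\alpha_{i+j}$ for some $j\ge1$. For $T_0$ large enough to absorb the implied constant, we obtain
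\[
\mathcal A\alpha_i^s\le\exp(O(mT_0))\alpha_i^s+\omega^{2s}\max_{j\ge1}(\alpha_{i-j}\alpha_{i+j})^{s/2}.
\]
Put $f=\sum_i\eta^{i(2m-i)}\alpha_i^s$ with $0<\eta<1$. Then $\eta^{i(2m-i)}(\alpha_{i-j}\alpha_{i+j})^{s/2}\le\eta f$. So $\mathcal Af\le\exp(O(mT_0))f$ if $\eta$ is small.

Finally, $\mathcal A^jf(g)$ is the average of $f(a_{jT_0}n(S)g)$ over $S=S_1+\exp(-2T_0)S_2+\cdots$ with $S_1,\dots,S_j\in I$. The density of $S$ on $I/2$ equals that of $S_1$, and the lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{count}}

\begin{prop}\label{lagcount}
Let $g$ lie in a compact set, and let $0<M'\le M$. The number of $(M^{-8/m},k)$-null Lagrangians of height at most $M'$ is $\ll (M')^{m/2}M^{O(k+1)}$.
\end{prop}

\begin{proof}
By choosing vectors that attain the minima, we see that there are $\ll M^{2m+1}$ subspaces of height at most $M$. This suffices when $k>e_0m/10$, so assume that $k\le e_0m/10$.

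Define $T$ by $\exp(Te_0m)=M^4$. Then $\rho=\exp(-2T)\ge M^{-8/m}$. If $X$ is one of our Lagrangians, then (\ref{flow}) shows that for all $\kappa$ in some ball of radius $\rho$, the height of $X$ with respect to $a_T^\kappa g$ is at most
\[
y\asymp M'\exp(-T(e_0m-2k)).
\]
We have $y\ll M^{-11/5}$, while $\alpha_i(a_T^\kappa g)\ll M^2$ for $i\le m/2$. So Lemma \ref{localcount} applies. Integrating over $\kappa$, and using Lemma \ref{moment} and (\ref{dimK}), we find that the number of $X$ is
\[
\ll\rho^{-\dim\cK}y^s\int_\cK\alpha(a_T^\kappa g)^s\,d\kappa\ll\exp(Te_0m^2/2)\,y^{m/2}M^{O(1)}\ll(M')^{m/2}M^{O(k+1)}.\qedhere
\]
\end{proof}

Now let $\gamma\in\cM(M)$ satisfy $k_\epsilon(x^{-1}\gamma x)\le k$, where we may take $\epsilon=M^{-9/m}$. For an involution of the first kind, its graph is $(O(\epsilon),O(k))$-null for $g=(x_\infty^{-1},x_\infty^{-1})$. For the second kind, the same holds for $g=(x_\infty^{-1},zx_\infty^{-1})$, where $z$ is one of $\ll\epsilon^{-1}$ bounded scalars in the isometry group $GL(\St)$ of $V_0$. Proposition \ref{count} follows.

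\section{Diophantine approximation}\label{secdio}

This section proves Theorem \ref{inverse}. We enlarge $M$ by a constant factor so that it bounds the heights of the graphs, and we put $H=M^{1/em}$. We may assume that $\epsilon$ is exactly a large negative power of $H$, to be chosen last. Unless stated otherwise, $g=(x_\infty^{-1},x_\infty^{-1})$, so that nonzero lattice vectors have length $\gg1$. We identify $V$ with $x_\infty^{-1}V$ accordingly. A set of Lagrangians is \emph{sparse} if it has $\ll M^{m/2-A}$ elements. Dyadic decompositions cost a power of $\log M$, which we absorb into $M^{O(1)}$.

\subsection{Lagrangians with a long vector}

\begin{lemma}\label{long}
There is $C_1$ such that if $P=H^{C_1}$ and $\epsilon\le P^{-1}$, then the $\epsilon$-null Lagrangians with $\Ht(X)\le M$ and $h_m(X)>P$ form a sparse set.
\end{lemma}

\begin{proof}
Apply Lemma \ref{descent}, and fix dyadic ranges for $R$ and $h$. The Lagrangian $X'$ is $(\epsilon,e_0)$-null. By Proposition \ref{lagcount}, there are $\ll M^{m/2+O(1)}(Rh)^{-em/2}$ choices for it. There are then $\ll MR^{em}$ choices for $X_1$, and $\ll h^{2e}\ll M^2$ for $X$. The total is $\ll M^{m/2+O(1)}(R/h)^{em/2}$. This is enough if $R\le hH^{-C_2}$, where $C_2$ depends only on $e$ and $A$.

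Suppose that $R>hH^{-C_2}$. We fix $X'$ and count $X_1$ differently. Let $S\subset X'_0$ be a real subspace of codimension at most $e_0$ that is within $\epsilon$ of some $L_\kappa$. Let $S'$ be the set of $u\in S$ such that $B(u,\xi u')=0$ for all $\xi\in\cE$ and all $u'\in X'_0$ orthogonal to $S$. It has codimension $O(1)$, and
\begin{equation}\label{Sprime}
B(u,\xi u')\ll\epsilon|u||\xi||u'|\qquad(u\in S',\ u'\in X'_0).
\end{equation}

Let $v\in X$ attain the last minimum. Its class $\overline v\in V^\sq/X'$ determines $X_1$, which is the annihilator of $v\cD$ in $X'$. If $u\in S'$ satisfies $B(u,\cD_0v_0)=0$, then $u\in X_0$, and so $B(u,\theta v_0)\ll\epsilon h|u|$ by (\ref{nullform}). Hence the functional $B(\cdot,\theta v_0)$ on $S'$ is within $O(\epsilon h)$ of $B(\cdot,d'v_0)$ for some $d'\in\cD_0$. As $\theta\notin\cD_0$, we may normalize $\theta-d'$ to obtain $\xi\in\cE$ with $|\xi|=1$ and
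\begin{equation}\label{slab}
B(u,\xi v_0)\ll P^{-1}h|u|\qquad(u\in S').
\end{equation}
We may take $\xi$ in a fixed set of $\ll P^{O(1)}$ elements. By (\ref{Sprime}), we may also replace $v_0$ by its component orthogonal to $X'_0$, which depends only on $\overline v$.

The top singular value of $\xi$ on $L_\kappa$ has multiplicity at least $a\ge m/2$. So the form $B(u,\xi u')$, for $u\in S'$ and $u'$ orthogonal to $X'_0$, has at least $m/3$ singular values $\gg1$. Thus (\ref{slab}) confines $\overline v$ to a box with $em$ sides, all of length $\ll h$, and at least $m/3$ of them of length $\ll h/P$. The lattice in $V^\sq/X'$ has bounded minima and covolume $\gg M^{-1}$, and $h/P\ge1$. So there are $\ll Mh^{em}P^{-m/4}$ choices for $\overline v$. The total is now
\[
\ll M^{m/2+O(1)}(h/R)^{em/2}P^{-m/4}\le M^{m/2+O(1)+C_2/2-C_1/4e},
\]
and we take $C_1$ large.
\end{proof}

We fix this value of $P$ from now on.

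\subsection{Counting one vector at a time}

The next bound holds for arbitrary $g$, and involves only the minima of the Lagrangians being counted.

\begin{lemma}\label{greedy}
Let $g$ be arbitrary, let $h_1\le\dots\le h_m\ll P$, and let $\delta\le P^{-6e}$. Put $h_i^+=\max(1,h_i)$ and $M^+=\prod(h_i^+)^e$. Let $0\le j_0\le m/4$, and let $J$ be the number of vectors in $\Lambda^\sq$ of length at most $h^+_{2j_0+C_0}$. Then the number of $\delta$-null Lagrangians $X$ with $h_i(X)\asymp h_i$ for all $i$ is
\[
\ll P^{O(m)}J^{j_0}(M^+)^{m/2-j_0}.
\]
The constant in the exponent depends only on $e$.
\end{lemma}

\begin{proof}
We pass repeatedly to subfamilies. At stage $j$, all Lagrangians in the family contain the same lattice vectors $v_1,\dots,v_j$. These have the property that the map $\cE^j\to V_0^\sq$ sending $(\xi_i)$ to $\sum\xi_iv_{i,0}/|v_i|$ is bounded below. Let $Z$ be its image. It is free of rank $2j$ over $\cD_0$, and is within $O(\delta)$ of $X_0$ for each $X$ in the family.

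For $1\le h\ll P$, put $\mathcal N(h)=\prod\max(1,h/h_i)^e$. We claim that the union of the family contains
\begin{equation}\label{union}
\ll\mathcal N(h)\prod_{i>2j}(hh_i^+)^e
\end{equation}
lattice vectors $v$ of length $\ll h$.

To see this, fix one $X$ in the family, and let $W_i$ be the span of its first $i$ minima. For $i=2j+1,\dots,m$, choose a unit vector $u_i\in(W_i)_0$ that is orthogonal to $Z$ and to the earlier modules $\cD_0u_{i'}$, and for which $\cD_0\to\cD_0u_i$ is bounded below. This is possible by counting ranks. Approximating a large multiple of $h_i^+u_i$ gives a lattice vector $w_i\in W_i$ of length $\asymp h_i^+$ whose direction is close to $u_i$. The $\Phi(w_i,v)$ take $\ll\prod_{i>2j}(hh_i^+)^e$ sets of values.

Suppose that $v$ and $v'$ give the same values. Then $B(\cdot,v-v')$ vanishes on the modules $\cD_0w_{i,0}$, and it is $\ll\delta P$ on the unit ball of $Z$ by (\ref{nullform}). These spaces are uniformly independent, and their sum has dimension $e_0m$ and is within $O(\delta)$ of $X_0$. So $B(\cdot,v-v')\ll\delta P$ on the unit ball of $X_0$. If $w\in X$ attains one of the minima, then $\Phi(w,v-v')$ has size $\ll P^2$, and size $\ll\delta P^2$ at $v_0$. Its norm to $\Q$ is $\ll\delta P^{2e}$, so it vanishes. Hence $v-v'\in X^\perp=X$, and (\ref{union}) follows.

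Suppose that $l=2j+C_0<m$. For each $X$ in the family, apply Lemma \ref{free}(1) to a free submodule of $(W_l)_0$ of rank $C_0$ that is orthogonal to $Z$. Let $u$ be the resulting vector. There are $\gg\mathcal N(h_l^+)$ lattice vectors of $X$ within $O(h_l^+)$ of a large fixed multiple of $h_l^+u$, and each is a permissible choice of $v_{j+1}$. By (\ref{union}), one vector is permissible for a proportion
\[
\gg\prod_{i>2j}(h^+_{2j+C_0}h_i^+)^{-e}
\]
of the family, and we pass to that subfamily. For $j<j_0$ we use instead the trivial lower bound $\gg J^{-1}$ for this proportion.

When the process stops we have $m-2j\le C_0$. Take $h$ to be a large multiple of $P$. Each remaining $X$ has $\gg\mathcal N(h)^m$ bases consisting of lattice vectors of length at most $h$. So (\ref{union}) shows that $\ll P^{O(m)}$ Lagrangians remain.

It remains to multiply the losses for $j\ge j_0$. We bound $(h_l^+)^{m-2j}$ by $(h_l^+h_{l+1}^+)^{m/2-j}$. The total exponent of $(h_i^+)^e$ is then zero for $i\le2j_0$, and otherwise at most
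\[
(i/2-j_0+1)+(m/2-i/2+C_0)=m/2-j_0+C_0+1.
\]
As $M^+\ll P^{em}$, this proves the lemma.
\end{proof}

\subsection{The action of $\theta$ on short vectors}

Put $\rho=\epsilon^{1/4}$.

\begin{lemma}\label{closure}
There is $C_3$, independent of the choice of $\epsilon$, such that the following holds if $\epsilon$ is a sufficiently large negative power of $H$. Outside a sparse set, every $O(\epsilon)$-null Lagrangian $X$ of height at most $M$ has $h_m(X)\le P$ and satisfies:

\smallskip
\noindent
$(\star)$ For each $v\in X\cap\Lambda^\sq$ with $|v|\le H^{1/2}P$, the vector $\theta v$ is within $\rho H^{C_3}$ of the real span of at most $C_3$ vectors in $X\cap\Lambda^\sq$ of length at most $H^{C_3}$.
\end{lemma}

\begin{proof}
By Lemma \ref{long}, we may assume that $h_m(X)\le P$. Put $i_0=2j_0+C_0$. If $h_{i_0}(X)\le H^{1/4}$, then $J\ll M^{1/2}$ in Lemma \ref{greedy}, so there are $\ll M^{m/2+O(1)-j_0/2}$ such $X$. Taking $j_0$ large in terms of $e$ and $A$, we may therefore assume that
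\begin{equation}\label{fewshort}
h_{i_0}(X)>H^{1/4}.
\end{equation}

Call a nonzero $v\in\Lambda^\sq$ \emph{free} if $|v|\le HP$ and $|\xi v_0|\ge\eta|\xi||v|$ for all $\xi\in\cE$, where $\eta$ is a small constant depending on $\bG$. Let $u\in X_0$ be given by Lemma \ref{free}(1). Every lattice vector within $O(H^{1/2}P)$ of $HPu/2$ is free. So each $v$ in $(\star)$ is a difference of two free vectors of $X$, and it suffices to prove the conclusion of $(\star)$ for free $v$. There are $\ll M^{O(1)}$ free vectors. We fix one, and consider the $X$ that contain it.

Project $v_0$ to a graph $L_\kappa$ close to one of these $X$, and let $Z$ be the $\cE$-module generated by the projection. It has dimension $2e_0$, and is within $O(\epsilon)$ of $\cE v_0$. For each of our $X$, we may change its $\kappa$ by $O(\epsilon)$ so that $Z\subset L_\kappa$. Let $b$ act by $\rho$ on $Z$, by $\rho^{-1}$ on $\{(u,-u'):(u,u')\in Z\}$, and trivially on the orthogonal complement of these two spaces. Then $b$ is $\cD$-linear and preserves $B$ and $L_\kappa$. Its singular values on $L_\kappa$ are $1$ and $\rho$.

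Since $\epsilon=\rho^4$, it follows that $X$ is $O(\rho^2)$-null with respect to $bg$, and that its minima with respect to $bg$ are $\ll P$. Moreover, every subspace $W\subset X$ satisfies
\begin{equation}\label{contract}
\Ht_{bg}(W)\asymp\Ht_g(W)\prod_{i=1}^{2e_0}\max(\rho,\sin\phi_i),
\end{equation}
where the $\cos\phi_i$ are the singular values of the orthogonal projection $Z\to W_0$. In particular, $\Ht_{bg}(X)\ll\rho^{2e_0}M$.

Apply Lemma \ref{greedy} to $bg$, with $j_0=0$. The number of $X$ with $M^+\le MH^{-C_4}$ is $\ll M^{m/2+O(1)-C_4/2e}$. If $C_4$ is large in terms of $e$ and $A$, these form a sparse set even after summing over $v$. For any other $X$, let $W$ be the span of its minima with respect to $bg$ that are less than $1$. Then
\[
\Ht_{bg}(W)\asymp\Ht_{bg}(X)/M^+\ll\rho^{2e_0}H^{C_4}.
\]
As $\Ht_g(W)\gg1$, we deduce from (\ref{contract}) that $\Ht_g(W)\ll H^{C_4}$, and that $\sin\phi_i\ll\rho H^{C_4}$ for all $i$. The first bound and (\ref{fewshort}) show that $W$ has dimension at most $i_0+4C_4$ and minima $\ll H^{C_4}$. The second shows that $\theta v$ is within $O(\rho H^{C_4}|v|)$ of $W_0$.
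\end{proof}

\subsection{Proof of Theorem \ref{inverse}}

We must pass from $(\star)$, which concerns one vector at a time, to a statement about $\theta$ as a whole. For this we use an argument of Flanders \cite{Fl}.

\begin{lemma}\label{flanders}
Let $\cG$ be a symmetric $k\times k$ matrix with entries in a $\Q$-vector space. Suppose that for each $u\in\{0,\dots,l+1\}^k$, the entries of $\cG u$ span a space of dimension at most $l$. Then the entries of $\cG$ span a space of dimension at most $l+l^2$.
\end{lemma}

\begin{proof}
Let $T_u$ be the map $w\mapsto{}^tw\cG u$ on $\Q^k$. Its minors of size $l+1$ are polynomials in $u$ of degree $l+1$ that vanish on the given grid. So $T_u$ has rank at most $l$ for all $u\in\Q^k$. Choose $u_*$ for which the rank is maximal. Every $T_u$ maps the kernel of $T_{u_*}$ into its image, as otherwise $T_{u_*+yu}$ would have larger rank for small rational $y\ne0$. Modulo this image, the symmetric form $\cG$ therefore factors through a quotient of $\Q^k$ of dimension at most $l$.
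\end{proof}

Let $X$ be the graph of some $\gamma\in\cM(M)$, and suppose that it satisfies the conclusions of Lemma \ref{closure}. We call a quantity \emph{moderate} if it is at most $H^{O(1)}$, and write $\approx$ for equality up to $\rho H^{O(1)}$. These exponents do not depend on the choice of $\epsilon$. Write $v=(v',v'')$ for the two components of $v\in V^\sq$.

Let $a_1,\dots,a_{em}$ be a reduced $\Z$-basis of $X\cap\Lambda^\sq$, and put $\cG_{ij}=B(a_i',\theta a_j')$. This matrix is symmetric by (\ref{theta}). If $u$ is a bounded integer vector, $(\star)$ gives
\begin{equation}\label{column}
\theta\sum_ju_ja_j\approx\sum_{k\le l}y_kw_k,\qquad \cG u\approx\sum_{k\le l}y_k\mathbf w_k,
\end{equation}
with $l\le C_3$, $y_k\in\R$, and $w_k\in X\cap\Lambda^\sq$ moderate and linearly independent. Here the $\mathbf w_k=(B(a_i',w_k'))_i$ are moderate integer vectors. They are independent because $X$ is a graph. We may take $C_3$ to be an integer. It follows that any $C_3+1$ entries of $\cG u$ satisfy a \emph{relation}, by which we mean that a nontrivial combination of them with moderate integer coefficients is $\approx0$.

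We claim that any $C_3^2+C_3+1$ entries of $\cG$ satisfy a relation. They lie in a principal submatrix of size $O(1)$. Consider the $\Q$-vector space with one generator for each entry of this submatrix on or above the diagonal. Divide it by the relations just found among the entries of this submatrix, for $u$ in the grid of Lemma \ref{flanders}. By that lemma, our entries are linearly dependent in the quotient. The linear system involved has size bounded in terms of $C_3$, and moderate coefficients. So Cramer's rule expresses such a dependence as a moderate integer combination of the relations, which proves the claim.

Fix exponents for which the claim holds, and choose a maximal set of entries $z_1,\dots,z_q$ that satisfy no relation with these exponents. Then $q\le C_3^2+C_3$. Every entry of $\cG$ has a nonzero moderate integer multiple that is $\approx$ a moderate integer combination of the $z_i$. By Cramer's rule applied to the second formula in (\ref{column}), the same is true of the $y_k$. Taking $u$ to be a coordinate vector, we obtain for each $j$ a nonzero integer multiple $u_j$ of $a_j$, and vectors $w_{ij}\in X\cap\Lambda^\sq$, such that
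\[
\theta u_j\approx\sum_{i\le q}z_iw_{ij}.
\]
All $u_j$ and $w_{ij}$ have length at most some moderate integer $P_1\ge H$ that does not depend on $\gamma$.

By Dirichlet's theorem, there is a moderate positive integer $b$ such that each $bz_i$ is within $P_1^{-4}$ of an integer. We now choose $\epsilon$ to be so large a negative power of $H$ that the errors above, multiplied by $b$, are less than $P_1^{-3}$. Then each $b\theta u_j$ is within $P_1^{-2}$ of a vector of $X\cap\Lambda^\sq$.

Call a $\Q$-basis $(f_j)$ of $V$ a \emph{$b$-basis} if $f_j\in\Lambda$, $|f_j|\le P_1$, and each $b\theta f_j$ is within $P_1^{-2}$ of a vector $\Theta f_j\in\Lambda$. Such a basis defines a $\Q$-linear map $\Theta$, and a bilinear form $Q(u,u')=B(u,\Theta u')$. Let $(\tilde f_j)$ be a second $b$-basis, with form $\tilde Q$. By (\ref{theta}), the integers $Q(\tilde f_i,f_j)$ and $\tilde Q(f_j,\tilde f_i)$ differ by at most $2P_1^{-1}$, so they are equal. Hence $\tilde Q$ is the transpose of $Q$. Taking the two bases to be the same shows that $Q$ is symmetric. Thus $Q=Q_b$ depends only on $b$.

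Both $(u_j')$ and $(u_j'')=(\gamma u_j')$ are $b$-bases. Because the lattice vector close to $b\theta u_j$ lies in the graph $X$, we have $\Theta\gamma u_j'=\gamma\Theta u_j'$. So $\gamma$ commutes with $\Theta$, and therefore preserves $Q_b$.

The basis $(a_j)$ is reduced and $\gamma$ is bounded. So the $u_j'$ have length $\gg1$ and uniformly independent directions, and $\|\Theta-b\theta\|\ll P_1^{-2}$. It follows that $Q_b$ is positive definite on $V_0$. Its logarithmic height is $\ll\log M$ by Cramer's rule. Finally, there are $H^{O(1)}=M^{O(1/m)}$ possible values of $b$. This completes the proof of Theorem \ref{inverse}.

\end{document}
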